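# Widths of resonances for a potential well in an island, up to and across the saddle energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a multidimensional semi-classical Schrödinger operator with a smooth potential well in an island, where the well meets the sea at a saddle point. We find the asymptotics, with prefactor, of the local average of the widths of the resonances. A single formula holds from fixed energies below the saddle up to $\mathcal O(h)$ above it, whatever the dynamics in the well. Below the saddle it is the instanton formula. At the saddle it is the Moldauer–Simonius formula for a quantized transition state. In the same range we obtain Weyl asymptotics with remainder $\mathcal O(h^{1-n})$.

**Résumé.** Nous déterminons la largeur moyenne des résonances d'un puits dans une île, uniformément depuis le régime de l'effet tunnel jusqu'à l'énergie du col, sans hypothèse sur la dynamique dans le puits.

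**2020 Mathematics Subject Classification.** 35B34, 35J10, 35P20, 81Q20.

**Key words and phrases.** Resonance widths, potential well, saddle point, tunnel effect, instanton.

## 1. Introduction and main result

Let $n\ge2$, $V\in C^\infty(\mathbb R^n;\mathbb R)$, and
$$P=-h^2\Delta+V(x),\qquad p(x,\xi)=\xi^2+V(x).\tag{1.1}$$
We use the geometric setting of Sjöstrand and Zerzeri [SZ], but require analyticity only near infinity. For some $C,E_0>0$,
$$V\text{ is holomorphic in }\{|\Re x|>C,\ |\Im x|<|\Re x|/C\}\text{ and tends to }-E_0\text{ at infinity there.}\tag{1.2}$$
The resonances near $]-E_0,\infty[$ are the eigenvalues of the operator $P_\theta$ obtained by complex scaling outside a large ball [Hu]. We count them with multiplicity, and call $|\Im z|$ the width of $z$.

The set $\{V<0\}$ is assumed to have two components, the bounded well $\mathscr U_0$ and the sea $\mathscr S_0$, with
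$$\{V\le0\}=\overline{\mathscr U}_0\cup\overline{\mathscr S}_0,\qquad \overline{\mathscr U}_0\cap\overline{\mathscr S}_0=\{0\},\qquad dV\neq0\text{ on }\partial\mathscr U_0\setminus\{0\}.\tag{1.3}$$
The origin is a non-degenerate saddle point, with the sea on the side $x_n>0$:
$$V=V_2+\mathcal O(|x|^3),\qquad V_2=\tfrac14\big(\mu_1^2x_1^2+\dots+\mu_{n-1}^2x_{n-1}^2-\lambda^2x_n^2\big),\qquad \mu_j,\lambda>0.\tag{1.4}$$
Finally,
$$\text{apart from }(0,0),\text{ no }H_p\text{-trajectory of energy }0\text{ over }\overline{\mathscr S}_0\text{ is bounded.}\tag{1.5}$$

For $E<0$ let $\mathscr U_E$ and $\mathscr S_E$ be the parts of $\{V\le E\}$ in $\mathscr U_0$ and $\mathscr S_0$. Let $S(E)$ be their distance for the Agmon metric $(V-E)_+dx^2$. For $E\le0$ let $\omega(E)$ be the volume of $\{p\le E,\ x\in\mathscr U_0\}$. We extend $\omega$ to a $C^1$ function near $0$.

At a fixed energy $E<0$ for which the sea is non-trapping, the widths are $\mathcal O(e^{-(2S(E)-o(1))/h})$ and the real parts obey the Weyl law; see [HS], [CDKS], [NSZ]. Asymptotics of the widths are known near the bottom of the well [HS], [FLM], and in dimension one, where the barrier top is also understood [FR], [BFRZ]. For highly excited states with $n\ge2$, Dalla Venezia and Martinez [DM] showed that the exponent $2S(E)$ is optimal, for analytic potentials and under an assumption on the resonant state.

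At the saddle energy, [SZ] counts the resonances in boxes of size $\varepsilon$, where $h\to0$ first and then $\varepsilon\to0$. It shows that most of them have width $o(\varepsilon)$. The actual size of the widths, and the way in which they cease to be exponentially small, are not determined there. These are the questions studied here.

A minimal Agmon geodesic from $\mathscr S_E$ to $\mathscr U_E$ can be parametrized as a solution $\gamma:[0,T]\to\mathbb R^n$ of $\ddot\gamma=2V'(\gamma)$. It is at rest at its end points $x_+\in\partial\mathscr S_E$ and $x_-\in\partial\mathscr U_E$. It therefore extends to a $2T$-periodic trajectory of $\xi^2-V$, called the *instanton*. Let $\mathcal P$ be its linearized Poincaré map. We say that $E\in\,]-E_0,0[$ is *admissible* if

- $\mathscr U_E\ne\emptyset$, and $dV\neq0$ on $V^{-1}(E)$;
- no $H_p$-trajectory of energy $E$ over $\mathscr S_E$ is bounded;
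- the minimal geodesic is unique, and $\det(1-\mathcal P)\ne0$.

In Appendix A we check that the admissible energies form an open set, which contains all negative energies close to $0$. The eigenvalues of $\mathcal P$ are $e^{\pm\ell_j(E)}$ with $\ell_j(E)>0$. Moreover $S(E)\sim-\pi E/\lambda$ and $\ell_j(E)\to2\pi\mu_j/\lambda$ as $E\to0^-$. For $E\ge0$ we put $S(E)=-\pi E/\lambda$ and $\ell_j(E)=2\pi\mu_j/\lambda$. Define
$$\Lambda(E)=\Lambda(E;h)=\sum_{\alpha\in\mathbb N^{n-1}}\ln\Big(1+\exp\Big(-\frac{2S(E)}h-\sum_{j=1}^{n-1}\ell_j(E)\big(\alpha_j+\tfrac12\big)\Big)\Big).\tag{1.6}$$

**Theorem 1.1.** *Assume (1.2)–(1.5). Let $E_1<0$ be such that all energies in $[E_1,0[$ are admissible, as is the case when $|E_1|$ is small. Let $C_0>0$. For $E_1\le a<b\le C_0h$, let $\mathrm{Res}(a,b)$ be the set of resonances in $[a,b]+i[-C_0h,0]$. Then, as $h\to0$:*

*(A) Uniformly in $a,b$,*
$$\#\,\mathrm{Res}(a,b)=(2\pi h)^{-n}\big(\omega(b)-\omega(a)+\mathcal O(h)\big).$$

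*(B) If $(b-a)/h\to\infty$, then*
$$\sum_{z\in\mathrm{Res}(a,b)}\frac{|\Im z|}{\Lambda(\Re z)}=\frac{b-a}{4\pi}\,(1+o(1)).\tag{1.7}$$

*(C) Suppose that $a,b\to E_*$, where either $E_*=0$, or the $H_p$-trajectory through $(x_-(E_*),0)$ is not periodic. Then (1.7) holds as soon as $b-a\ge h/C_0$.*

Thus the mean width at energy $E$ is $(2\pi h)^n\Lambda(E)/(4\pi\omega'(E))$. When $E/h\to-\infty$, this is equivalent to
$$\frac{(2\pi h)^n}{4\pi\,\omega'(E)}\ \frac{e^{-2S(E)/h}}{|\det(1-\mathcal P)|^{1/2}}.\tag{1.8}$$
In particular, every resonance in the region has width $\mathcal O(h)e^{-2S(\Re z)/h}$. Every window of length $Ch$, with $C$ large, contains one of width at least $h^ne^{-2S(\Re z)/h}/C$.

At the saddle, (C) gives, for fixed $s_1<s_2$,
$$\frac1h\sum_{z\in\mathrm{Res}(hs_1,hs_2)}|\Im z|\longrightarrow\frac1{4\pi}\int_{s_1}^{s_2}\Lambda_0(s)\,ds,\qquad \Lambda_0(s)=\sum_\alpha\ln\big(1+e^{2\pi(s-e_\alpha)/\lambda}\big),\tag{1.9}$$
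where $e_\alpha=\sum_j\mu_j(\alpha_j+\frac12)$. So the transition takes place on the scale $h$, and the mean width there is of order $h^n$. The total width depends only on $V''(0)$, and a new decay channel opens at each transversal level $he_\alpha$.

The theorem also gives the thermal decay rate on both sides of the crossover temperature $h\lambda/2\pi$.

**Corollary 1.2.** *For $\tau>0$ put $Y=\sum_{z\in\mathrm{Res}(E_1,C_0h)}|\Im z|\,e^{-\tau\Re z/h}$.*

*(a) If $2S(E)+\tau E\ge c|E|$ on $[E_1,0]$ for some $c>0$, which implies $\tau<2\pi/\lambda$, then*
$$\lim_{C_0\to\infty}\lim_{h\to0}\frac\tau h\,Y=\frac1{4\sin(\tau\lambda/2)}\prod_j\frac1{2\sinh(\tau\mu_j/2)}.$$

*(b) If $2S(E)+\tau E$ attains its minimum over $[E_1,0]$ only at $E_*\in\,]E_1,0[$, and $S''(E_*)>0$, then*
$$Y\sim\frac1{4\pi}\Big(\frac{\pi h}{S''(E_*)}\Big)^{1/2}\ \frac{e^{-(2S(E_*)+\tau E_*)/h}}{\prod_j2\sinh(\ell_j(E_*)/2)}.$$

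These formulas were predicted by formal arguments in physics and chemistry. Formula (1.8) is due to Miller [Mi] and, for resonances of chaotic wells, to Creagh and Whelan [CW]. The logarithm in (1.6) is the relation of Moldauer [Mo] and Simonius [Si] between mean widths and transmission coefficients; see also [PRM]. Corollary 1.2 corresponds to the "$\Im F$" formulas of Langer [La], Callan–Coleman [CC] and Affleck [Af]. We know of no earlier proof of these formulas for the resonances of a general well with $n\ge2$.

We do not treat energies $E\gg h$ above the saddle, so the theorem does not contain the part of [SZ] that concerns fixed positive energies. We also give no asymptotics for individual widths, which depend on the eigenfunctions of the well.

## 2. Outline

For $E_1\le E\le C_0h$, consider the positive measure
$$\nu_{E,h}=\frac{4\pi}h\sum_{\Im z\ge-C_0h}\frac{|\Im z|}{\Lambda(\Re z)}\ \delta_{(\Re z-E)/h},\tag{2.1}$$
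where the sum is over the resonances near $[E_1,0]$. Parts (B) and (C) will be deduced from the following statement.

**Proposition 2.1.** *There is $\tau_0>0$ such that the following holds along every sequence $(E,h)$ with $h\to0$. The measures $\nu_{E,h}$ are locally bounded, every vague limit $\nu$ is tempered, and*
$$\int g\,d\nu=\int g\,ds\qquad\text{whenever }\hat g\in C_0^\infty(]-\tau_0,\tau_0[).\tag{2.2}$$
*If $E\to E_*$ with $E_*$ as in (C), then $\nu$ is the Lebesgue measure.*

As in [HS] and [SZ], we fill the well, dilate near the saddle and use a relative determinant. Section 4 shows that the resolvent of the filled operator continues to a strip of width $\mathcal O(h)$, uniformly up to the saddle energy. In Section 5 we form a determinant $\Theta$ which has modulus one on the real axis and vanishes at the conjugates of the resonances. Green's formula expresses the total width through $\ln|\Theta|$ in the upper half-plane.

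In that half-plane the well enters only through the self-adjoint resolvent of $P$. This is why nothing needs to be known about its long time dynamics. At the saddle, strong resolvent convergence reduces $\Theta$ to an explicit product (Section 6). Below the saddle, $\Theta$ is close to $1$, and we obtain a pairing of the spectral densities of the well and of the sea. We compute it in Sections 7 and 8. Section 9 completes the proof.

## 3. Dilations and filling of the well

Fix a sequence $(E,h)$. After passing to a subsequence, we are in one of three cases. In each we choose a scale $\varepsilon$ and put $\hbar=h/\varepsilon$.

- **Case I:** $E=\mathcal O(h)$. Translating the measure, we may take $E=0$. Here $\hbar$ is a small constant, to be fixed in Section 4, and $\varepsilon=h/\hbar$.
- **Case II:** $E\to0$ and $E/h\to-\infty$. Here $\varepsilon=|E|$, so $\hbar\to0$.
- **Case III:** $E\to E_*<0$. Here $\varepsilon=1$, so $\hbar\to0$.

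Until the end of Section 8 we work in dilated variables, unless we state otherwise. Thus $V$ now stands for $\varepsilon^{-1}(V(\sqrt\varepsilon\,x)-E)$, and $P=-\hbar^2\Delta+V$. The new $P/\hbar$ is unitarily equivalent to the old $(P-E)/h$. We write its resonances as $\zeta_j=s_j-i\Gamma_j$, and study them in a fixed large square
$$\mathcal R=\,]-L,L[\,+\,i\,]-L,L[\,.$$
In the three cases, $V$ converges in $C^\infty_{\rm loc}$ to $V_2$, to $1+V_2$, and to the original $V-E_*$ respectively. In cases II and III we write $S=S(E)/\varepsilon$, so that $S/\hbar=S(E)/h$. The dilation does not change $T$ or $\mathcal P$. All constants are independent of $h$.

In the original variables, choose a bounded open set $\widetilde{\mathscr U}\supset\overline{\mathscr U}_0\setminus\{0\}$ which coincides with $\{x_n<0\}$ near $0$, and whose closure meets $\overline{\mathscr S}_0$ only at $0$. We keep the same letter for its dilate. We now define a compactly supported potential $W\ge0$ that fills the well.

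In cases II and III, put $\Omega_\delta=\{x\in\widetilde{\mathscr U};\ V<\delta\langle x\rangle^2\}$, with $\delta>0$ small and fixed. Choose a smooth $\vartheta\ge0$ with $r+\vartheta(r)\ge\delta$ for all $r$, and $\vartheta(r)=0$ for $r\ge2\delta$. Let $W=\langle x\rangle^2\vartheta(V/\langle x\rangle^2)$ in $\widetilde{\mathscr U}$, and $W=0$ elsewhere. This function is smooth because $V\ge c\langle x\rangle^2$ on $\partial\widetilde{\mathscr U}$.

In case I we want the variables to separate near the saddle. Choose a smooth non-increasing function $w_0$ with $w_0(r)=0$ for $r\ge1$, $w_0(r)=\lambda^2r^2$ for $r\le-1$, and $w_0(r)>\lambda^2r^2/4$ for $r\le0$. Put
$$W(x)=w_0(x_n)\,\kappa_0(\sqrt\varepsilon x)+\varepsilon^{-1}\kappa_1(\sqrt\varepsilon x).$$
Here $\kappa_0\ge0$ is a cutoff with small support, equal to $1$ near $0$. The smooth function $\kappa_1\ge0$ has compact support in the original $\widetilde{\mathscr U}$, and is large on the part of $\overline{\mathscr U}_0$ where $\kappa_0\ne1$.

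In all cases, set
$$U=V+W,\qquad Q=P^{\rm ext}=P+W,\qquad w=W/\hbar .$$
Let $Z$ be the union of the balls $B(x,c\langle x\rangle)$ with $x\in\widetilde{\mathscr U}\cup\operatorname{supp}W$. For $c$ and $r_0$ small enough, (1.3) and (1.4) give
$$V,\,W=\mathcal O(\langle x\rangle^2),\qquad\partial^\alpha V,\ \partial^\alpha W=\mathcal O(1)\quad\text{for }|\alpha|\ge2,\tag{3.1}$$
$$U\ge c\langle x\rangle^2\text{ on }Z,\text{ except on a fixed bounded set in case I.}\tag{3.2}$$
In cases I and II we have in addition
$$|x|\le r_0/\sqrt\varepsilon,\quad U\le c\langle x\rangle^2\quad\Longrightarrow\quad x_n>c\langle x\rangle,\quad-\partial_{x_n}U\ge c\langle x\rangle.\tag{3.3}$$

## 4. Study of $P^{\rm ext}$

We begin with a remark on the flow, in the original variables. If $r_0$ is small, then
$$\text{points with }p=0,\ |x|\le r_0,\ x_n>0,\ \xi_n\le0\text{ escape to infinity in backward time.}\tag{4.1}$$
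Indeed, $\ddot x_n\ge cx_n$ over the sea in some fixed ball $|x|\le r_1$. Suppose that points $\rho_j\to(0,0)$ of this kind do not escape. In backward time $x_n$ increases, so their trajectories reach $|x|=r_1$ at points $\rho_j'$, after times that tend to infinity. A trajectory that leaves a sufficiently large ball escapes. Hence any limit of the $\rho_j'$ has a trajectory which is bounded in both directions, contrary to (1.5).

**Proposition 4.1.** *There are $N_0,\hbar_0>0$ such that, for $\hbar\le\hbar_0$, $h$ small and $\zeta$ in a neighborhood of $\overline{\mathcal R}$, the operator $Q_\theta/\hbar-\zeta$ has an inverse $R_+(\zeta)$, and*
$$\|\langle x\rangle^{-N_0}R_+\langle x\rangle^{-N_0}\|+\|1_Z\langle x\rangle^{N_0}R_+\langle x\rangle^{-N_0}\|=\mathcal O(1).\tag{4.2}$$

**Proof.** The operator is Fredholm of index $0$, so it is enough to estimate $u$ in terms of $f=(Q_\theta/\hbar-\zeta)u$. We use the standard elliptic and propagation estimates [DZ, Appendix E]. If the backward flow carries every characteristic point of the microsupport of $A$ into the elliptic set of $A'$, then
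$$\|Au\|\le C\|A'u\|+C\|f\|+\mathcal O(\tilde h^\infty)\|u\|.\tag{4.3}$$
Here $\tilde h$ is the semi-classical parameter, and the last two norms are taken near the trajectories involved. Where the operator is self-adjoint, this follows from Egorov's theorem and Duhamel's formula, so $C$ does not depend on the order of the remainder. No $A'$ is needed for trajectories that reach the scaled region. In case III all trajectories do, and the proposition follows.

In cases I and II we apply (4.3) on dyadic scales. The substitution $x=2^kx'$ turns $Q/\hbar$ into
$$\hbar_k^{-1}\big(-\hbar_k^2\Delta+4^{-k}U(2^kx')\big),\qquad \hbar_k=4^{-k}\hbar .$$
For $\langle x\rangle\asymp2^k$, this potential is bounded in $C^\infty$ where $U\le c\langle x\rangle^2$. Where $U\ge c\langle x\rangle^2/2$, no smoothness is needed: integration by parts gives
$$\|\chi u\|\le C\hbar_k(\|\chi f\|+\|\tilde\chi u\|)\tag{4.4}$$
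for cutoffs at scale $2^k$ with $\tilde\chi=1$ on $\operatorname{supp}\chi$, and this can be iterated.

Let $k_0$ be the largest integer with $2^{k_0+6}\le r_0/\sqrt\varepsilon$, so that $\hbar_{k_0}\asymp h$. For $0\le k\le k_0+1$ put
$$\mathcal C_k=\{\xi^2+U=0,\ |x|\le r_0/\sqrt\varepsilon,\ c2^k\le x_n\le c2^{k+1}\},\qquad\mathcal I_k=\mathcal C_k\cap\{\xi_n\le0\}.$$
Let $a_k$ and $b_k$ be the norms of $u$ microlocalized, in the calculus at scale $2^k$, to small neighborhoods of $\mathcal I_k$ and $\mathcal C_k$. Put $b_{-1}=0$. Let $u_k$ be the norm of $u$ on $\{\langle x\rangle\le2^k\}$ if $k\le k_0$, and on $\mathbb R^n$ if $k>k_0$. With $m$ large and fixed, and $N$ to be chosen, put
$$d_k=\|f\|_{L^2(\langle x\rangle\ge2^{k-m})}+\hbar_k^Nu_{k+m}.$$

By (3.3), $\ddot x_n\ge cx_n$ along the characteristic flow. Hence, within a bounded time and without leaving the scale $2^k$, the backward flow carries points near $\mathcal I_k$ into $\mathcal I_{k+1}$. In the same way it carries points near $\mathcal C_k$ into $\mathcal C_{k-1}$ or $\mathcal I_{k+1}$, and only the second alternative occurs for $k=0$. With $C_1\ge1$ independent of $N$, we get for $k\le k_0$
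$$a_k\le C_1a_{k+1}+C_Nd_k,\qquad b_k\le C_1(b_{k-1}+a_{k+1})+C_Nd_k .$$
By (4.1), which is stable under small changes of the energy on $\mathcal I_{k_0+1}$, we also have $a_{k_0+1}\le C_Nd_{k_0}$.

At energy $0$, a backward trajectory over the sea that does not escape accumulates at $(0,0)$, by (1.5). By compactness, every characteristic point outside $\bigcup_{k\le k_0}\mathcal C_k$ therefore flows back to $\mathcal C_{k_0}$ or to the scaled region in bounded time. Together with the elliptic estimates, this gives
$$u_k\le C_N\sum_{l\le\min(k+m,k_0)}(b_l+d_l).$$

Put $\mathcal E=\sum_{l\le k_0}C_1^ld_l$. These inequalities give successively
$$a_k\le C_N\mathcal E,\qquad b_k\le C_N(2C_1)^k\mathcal E,\qquad u_k\le C_N(2C_1)^k\mathcal E.$$
If $2^{N_0}>2C_1$, it follows that
$$\|\langle x\rangle^{-N_0}u\|\le C_N\mathcal E,\qquad\mathcal E\le C\|\langle x\rangle^{N_0}f\|+C_N\hbar^N\sum_{l\ge0}(2C_1^24^{-N})^l\,\mathcal E .$$
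Choose $N$ with $4^N>2C_1^2$, and then $\hbar_0$ so small that the last term can be absorbed. This bounds the first term of (4.2). The bound on the second follows from it, (3.2) and the iterated estimate (4.4). $\square$

In case I we now fix $\hbar=\hbar_0$. From now on, all resolvents are restricted to the unscaled ball, which we take large. Put
$$R_-(\zeta)=R_+(\bar\zeta)^*,\qquad D=R_+-R_-,\qquad M_\pm=\partial_\zeta R_\pm-R_\pm1_ZR_\pm .$$
For $\pm\Im\zeta>0$ we have $R_\pm=(Q/\hbar-\zeta)^{-1}$. By (4.2) and Cauchy's inequality, $D$ and $M_\pm$ are $\mathcal O(1)$ between polynomially weighted spaces. Their kernels solve $(Q/\hbar-\zeta)v=0$ in each variable: everywhere for $D$, and in $Z$ for $M_\pm$.

We apply Agmon's estimate [DS, Chapter 6] on the balls $B(x,c'\langle x\rangle)$, and elliptic regularity, in each variable. This gives
$$|\partial^\alpha D(\zeta;x,y)|\le C_\alpha e^{-c(\langle x\rangle^2+\langle y\rangle^2)/\hbar}\quad\text{near }Z\times Z,\tag{4.5}$$
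and the same bound for $M_\pm$ near $\operatorname{supp}W\times\operatorname{supp}W$. The exceptional set in (3.2) does no harm, since $\hbar$ is fixed in case I. Consequently, for every $N$,
$$\|\langle x\rangle^N1_ZD1_Z\langle x\rangle^N\|_{\rm tr}+\|\langle x\rangle^Nw^{1/2}M_\pm w^{1/2}\langle x\rangle^N\|_{\rm tr}=\mathcal O(e^{-c/\hbar}).\tag{4.6}$$

In cases II and III, let $\phi_+$ and $\phi_-$ be the distances to the sea and to the well for the metric $V_+dx^2$. Since $U\ge V$, Agmon's estimate also gives, on bounded sets and for every $\epsilon>0$,
$$|\partial^\alpha D(\zeta;x,y)|\le C_{\alpha,\epsilon}\,e^{-(\phi_+(x)+\phi_+(y)-\epsilon)/\hbar}.\tag{4.7}$$
We take $\delta$ so small that $\phi_+\ge3S/4$ on $\overline\Omega_{3\delta}$; see Appendix A.

We need similar bounds for $\mathbf u(y)=1_{[-L,L]}(P/\hbar)\delta_y\in L^2$. By elliptic regularity, $\mathbf u$ and its derivatives are bounded by powers of $\langle y\rangle/\hbar$. Since $\|P_y\mathbf u(y)\|\le L\hbar\|\mathbf u(y)\|$, Agmon's estimates apply to this vector-valued function:
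$$\|\partial^\alpha\mathbf u(y)\|\le\begin{cases}Ce^{-c'\langle y\rangle^2/\hbar}&\text{where }V\ge c\langle y\rangle^2,\\ C_\epsilon e^{-(\min(\phi_+,\phi_-)(y)-\epsilon)/\hbar}&\text{on bounded sets, in cases II and III.}\end{cases}\tag{4.8}$$

## 5. Relative determinants

Let $G_\pm(\zeta)$ be the meromorphic continuation of $(P/\hbar-\zeta)^{-1}$ from $\pm\Im\zeta>0$. A real resonance would be an embedded eigenvalue, and (1.2) excludes these by the Kato–Agmon–Simon theorem [Sm]. So we can define the spectral densities of $Q/\hbar$ and $P/\hbar$:
$$\rho_s^+=\frac1{2\pi i}D(s),\qquad\rho_s^-=\frac1{2\pi i}\big(G_+(s)-G_-(s)\big).$$
Their kernels are smooth, real and symmetric.

Put $B_\pm=w^{1/2}R_\pm w^{1/2}$. The resolvent identity gives
$$(1-B_\pm)^{-1}=1+w^{1/2}G_\pm w^{1/2},\qquad G_\pm=R_\pm+R_\pm w^{1/2}(1-B_\pm)^{-1}w^{1/2}R_\pm .\tag{5.1}$$
Since $B_+-B_-$ is of trace class, we may define
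$$\Theta=\det\big((1-B_-)(1-B_+)^{-1}\big)=\det(1+K),\tag{5.2}$$
where
$$K=\langle x\rangle\,w^{1/2}Dw^{1/2}\,(1+w^{1/2}G_+w^{1/2})\,\langle x\rangle^{-1}.$$
In Sections 5, 6 and 9 we write $\zeta=s+iy$.

The function $\Theta$ is holomorphic in $\mathcal R\cap\{y\ge0\}$. It has modulus one for $y=0$, because $B_-=B_+^*$ there. We have $P_\theta/\hbar-\zeta=(1-wR_+)(Q_\theta/\hbar-\zeta)$. By the Gohberg–Sigal theory [DZ, Appendix C], the zeros of $\Theta$ in $y>0$ are therefore the $\bar\zeta_j$, with their multiplicities. Green's formula gives, for $F\in C_0^\infty(\mathcal R)$,
$$\sum_jF(\bar\zeta_j)=\frac1{2\pi i}\int_{\mathbb R}F\,\frac{\Theta'}\Theta\,ds+\frac1{2\pi}\iint_{y>0}\ln|\Theta|\,\Delta F\,ds\,dy.\tag{5.3}$$
If $F$ is odd in $y$, the first term vanishes and $\Delta F=\mathcal O(y)$.

We have $\|G_+\|\le1/y$ for $y>0$, and $w^{1/2}\langle x\rangle^{-1}=\mathcal O(\hbar^{-1/2})$. So (4.5)–(4.7) give
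$$\|K(\zeta)\|_{\rm tr}\le\frac\eta y,\qquad\eta=\begin{cases}C&\text{in case I,}\\ Ce^{-4S/(3\hbar)}&\text{in cases II and III.}\end{cases}\tag{5.4}$$

**Lemma 5.1.** *Let $K$ be a holomorphic trace class family in $\mathcal R\cap\{y>0\}$ with $\|K\|_{\rm tr}\le\eta/y$, and put $v=\ln|\det(1+K)|$. Let $J\Subset J'\Subset\,]-L,L[$ be intervals. For small $y_0$,*
$$\iint_{J\times]0,y_0[}y|v|\le C\eta y_0+Cy_0^2\int_{J'}|v(s+iy_0)|\,ds.\tag{5.5}$$
*If $\eta$ is small, then*
$$\iint_{J\times]0,L[}y|v|\le C\eta,\qquad\iint_{J\times]0,L[}y\,|v-\Re\operatorname{tr}K|\le C\eta^2|\ln\eta|.\tag{5.6}$$

**Proof.** The function $v$ is subharmonic, and $v_+\le\eta/y$. On the disc with center $s+iy_0$ and radius $y_0$, the mean value inequality gives
$$\iint v_-\le2\pi\eta y_0+\pi y_0^2|v(s+iy_0)|.$$
Integrate in $s$. A point at height $y<y_0$ is then counted with weight $2\sqrt{y(2y_0-y)}\ge2y$, and (5.5) follows. For $y\ge2\eta$ we have $|v-\Re\operatorname{tr}K|\le\|K\|_{\rm tr}^2\le\eta^2/y^2$. Combining this with (5.5) for $y_0=2\eta$ gives (5.6). $\square$

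**Proposition 5.2.** *In cases II and III, for $f\in C_0^\infty(]-L,L[)$,*
$$\sum_{\zeta_j\in\mathcal R}\Gamma_jf(s_j)=\pi\int f(s)\operatorname{tr}(w\rho_s^+w\rho_s^-)\,ds+o(e^{-2S/\hbar}).\tag{5.7}$$

**Proof.** By (5.4), $\Gamma_j\le\eta$ for all $\zeta_j\in\mathcal R$. Apply (5.3) with $F$ odd in $y$ and equal to $yf(s)$ near the real axis. By (5.6) we may replace $\ln|\Theta|$ by the harmonic function $\Re\operatorname{tr}K$, with an error $o(e^{-2S/\hbar})$. Green's formula turns the result into $-\frac1{2\pi}\int f\,\Re\operatorname{tr}K\,ds$. Finally, $\Re\operatorname{tr}K(s)=-2\pi^2\operatorname{tr}(w\rho^+_sw\rho^-_s)$. $\square$

## 6. The saddle point

**Proposition 6.1.** *In case I, the integrals of $y\,|\ln|\Theta||$ over compact subsets of $\mathcal R\cap\{y\ge0\}$ are bounded. For $F\in C_0^\infty(\mathcal R)$ odd in $y$,*
$$\sum_jF(\bar\zeta_j)\longrightarrow\frac1{4\pi}\int\Lambda_0(s)\,\partial_yF(s,0)\,ds.\tag{6.1}$$

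**Proof.** *Convergence of $\Theta$.* After a further fixed dilation by $\sqrt\hbar$, the operators $P/\hbar$ and $Q/\hbar$ converge on $C_0^\infty$ to $-\Delta+V_2$ and $-\Delta+V_2+w_\infty(x_n)$, where $w_\infty(r)=w_0(\sqrt\hbar\,r)/\hbar$. These limits are essentially self-adjoint on $C_0^\infty$, so we have strong resolvent convergence.

By (4.2) and Vitali's theorem, $R_\pm(\zeta)$ then converges weakly between the weighted spaces, for all $\zeta$ near $\overline{\mathcal R}$. By elliptic regularity the kernel of $D$ converges in $C^\infty_{\rm loc}$. By (4.5), $\langle x\rangle^Nw^{1/2}Dw^{1/2}\langle x\rangle^N$ converges in trace norm. The remaining factors of $K$ are bounded and converge strongly, together with their adjoints. Hence $\Theta\to\Theta_\infty$ locally uniformly in $y>0$, where $\Theta_\infty$ is given by (5.2) for the limit operators.

In the limit we may replace the weight $\langle x\rangle$ in $K$ by $\langle x_n\rangle$, and expand in Hermite functions of $x_1,\dots,x_{n-1}$. This gives
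$$\Theta_\infty(\zeta)=\prod_\alpha\Theta_1(\zeta-e_\alpha),$$
where $\Theta_1$ is the determinant for the one-dimensional pair $H=-\partial^2-\lambda^2x^2/4$ and $H+w_\infty$. The blocks of $K$ satisfy (5.4) with constants $\eta_\alpha$ such that $\sum\eta_\alpha<\infty$. Indeed, the weighted norms of the blocks of $w_\infty^{1/2}Dw_\infty^{1/2}$ are subharmonic near $\overline{\mathcal R}$, and their sum is bounded there.

*Computation of $\Theta_1$.* Let $D_\nu$ be the parabolic cylinder function, and put
$$f_\pm(x)=D_{-\frac12\pm i\zeta/\lambda}\big(e^{\mp i\pi/4}\sqrt\lambda\,x\big),\qquad g(x)=f_+(-x).$$
These functions solve $(H-\zeta)f=0$, and $f_\pm$ is $L^2$ at $+\infty$ when $\pm\Im\zeta>0$. With $\{a,b\}=ab'-a'b$, the classical Wronskian formulas give
$$|\{g,f_+\}|=\frac{\sqrt{2\pi\lambda}}{|\Gamma(\frac12-i\zeta/\lambda)|},\qquad|\{g,f_-\}|=\sqrt\lambda\,e^{-\pi\Re\zeta/(2\lambda)}.\tag{6.2}$$

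Let $\varphi\neq0$ be the solution of $(H+w_\infty-\zeta)\varphi=0$ that decays at $-\infty$, chosen holomorphic in $\zeta$ and real for real $\zeta$. Let $a_\pm$ be the value of $\{f_\pm,\varphi\}$ for large $x$. The formula for the one-dimensional Green function shows that $R_+-R_-=\kappa\,\varphi\otimes\varphi$, where $\kappa\varphi=f_+/a_+-f_-/a_-$ for large $x$. So, for $\Im\zeta>0$,
$$\Theta_1=1+\kappa\int\varphi\,w_\infty\psi\,dx,\qquad\psi=\varphi+(H-\zeta)^{-1}w_\infty\varphi .$$
The function $\psi$ solves $(H-\zeta)\psi=0$ and is $L^2$ at $-\infty$, so it is a multiple of $g$. For large $x$ we have $\psi-\varphi=\beta f_+$ with a constant $\beta$. Since $(H+w_\infty-\zeta)(\psi-\varphi)=w_\infty\psi$, integration against $\varphi$ gives $\int\varphi w_\infty\psi=\beta a_+$. Thus $\kappa\psi=\Theta_1f_+/a_+-f_-/a_-$ for large $x$. Taking the Wronskian with $g$, we obtain the identity of meromorphic functions
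$$\Theta_1=\frac{\{g,f_-\}\,a_+}{\{g,f_+\}\,a_-}.$$

For $\Im\zeta>0$ we have $a_+\ne0$ by self-adjointness. For real $\zeta$ we have $a_-=\bar a_+\neq0$, since $f_+$ and $f_-$ are independent. By (6.2), $\Theta_1$ has no zeros in $y\ge0$, is holomorphic across the real axis, and satisfies
$$|\Theta_1(s)|^2=\frac{e^{-\pi s/\lambda}}{2\cosh(\pi s/\lambda)}=\frac1{1+e^{2\pi s/\lambda}}.$$

*Conclusion.* We apply (5.6) to the factors with small $\eta_\alpha$. This shows that $y\ln|\Theta_\infty|$ is integrable up to the real axis, and that Green's formula may be used term by term:
$$\frac1{2\pi}\iint_{y>0}\ln|\Theta_\infty|\,\Delta F=-\frac1{2\pi}\sum_\alpha\int\ln|\Theta_1(s-e_\alpha)|\,\partial_yF(s,0)\,ds .$$
This is the right hand side of (6.1).

Since $\Theta_\infty$ has no zeros, $\ln|\Theta|\to\ln|\Theta_\infty|$ locally uniformly in $y>0$. The integrability of $y\ln|\Theta_\infty|$ implies that $y_0^2\int_{J'}|\ln|\Theta_\infty(s+iy_0)||\,ds\to0$ along some sequence $y_0\to0$. By (5.5), the contribution of $y<y_0$ to (5.3) is then arbitrarily small as $h\to0$. Both assertions follow. $\square$

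By (6.1), the positive measures $\sum\Gamma_j\delta_{\bar\zeta_j}$ converge vaguely to $(4\pi)^{-1}\Lambda_0(s)\,ds$, carried by the real axis. In the original variables, $\Lambda(hs)\to\Lambda_0(s)$ locally uniformly. As $L$ is arbitrary, Proposition 2.1 is proved in case I.

## 7. Turning points

In this section and the next we are in case II or III. We describe $\rho^\pm_s$ just inside the barrier, near $x_\pm$. To treat both at once, let $H=-\hbar^2\Delta+\mathcal V$ be $Q$ or $P$, with $x_0=x_+$ or $x_-$ respectively.

For $\sigma\in\mathcal V^{-1}(0)$ near $x_0$, let $y(r,\sigma)$ be the solution of $\ddot y=2\mathcal V'(y)$ that starts at rest from $\sigma$. We consider points $y=y(t,\sigma)$ with $t$ in a compact subset of $]0,t_0]$, where $t_0$ is small. The corresponding Agmon distance is
$$\phi(y)=\int_0^t\big(\tfrac14\dot y^2+\mathcal V(y)\big)dr=\mathcal O(t^3).$$

Write the heat kernel by the Feynman–Kac formula, and translate the Brownian bridge by the path $y(\cdot,\sigma)$, as in [ET]. The linear terms cancel, by the equation of motion and because $\dot y(0)=0$. We get the exact formula
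$$e^{-tH/\hbar}\delta_y=\hbar^{-n/4}e^{-\phi(y)/\hbar}\psi_y,\qquad\psi_y(x)=\hbar^{-n/4}\Psi\Big(\frac{x-\sigma}{\sqrt\hbar}\Big),\tag{7.1}$$
$$\Psi(X)=(4\pi t)^{-n/2}e^{-X^2/4t}\ \mathbb E\exp\Big(-\int_0^t\mathcal V_\hbar\big(y(r),(1-\tfrac rt)X+\beta_r\big)\,dr\Big).$$
Here $\beta$ is the bridge from $0$ to $0$ on $[0,t]$ for the generator $\Delta$, and
$$\mathcal V_\hbar(x,b)=\hbar^{-1}\big(\mathcal V(x+\sqrt\hbar\,b)-\mathcal V(x)-\sqrt\hbar\,\mathcal V'(x)\cdot b\big).$$

By (3.1), $\partial_b^\alpha\mathcal V_\hbar=\mathcal O(|b|^{(2-|\alpha|)_+})$. So if $t_0$ is small we may differentiate under the expectation, and $\Psi$ is bounded in the Schwartz space $\mathcal S$. When $\hbar\to0$ and $\sigma\to x_0$, it converges in $\mathcal S$ to a positive function $\Psi_t$, obtained by replacing $\mathcal V_\hbar$ by $\frac12\mathcal V''b\cdot b$. By Brownian scaling, $t^{n/2}\Psi_t(\sqrt t\,X)\to(4\pi)^{-n/2}e^{-X^2/4}$ in $\mathcal S$ as $t\to0$.

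For $\Xi\perp\mathcal V'(x_0)$ put
$$k_t(\Xi)=\int\delta(\mathcal V'(x_0)\cdot X)\,\Psi_t(X-\Xi)\,\Psi_t(X)\,dX .$$
As $t\to0$, the positive function $k_t$ concentrates at $0$, and its integral is equivalent to $(4\pi t|\mathcal V'(x_0)|)^{-1}$. Since $|\dot y(t)|\sim2t|\mathcal V'(x_0)|$, we have
$$2\pi|\dot y(t)|\,k_t\longrightarrow\delta_0\qquad(t\to0)\tag{7.2}$$
against bounded continuous functions.

Let $d\mathbf E(s)$ be the spectral measure of $H/\hbar$, and put $m_{y,y'}=\hbar^{-1/2}(d\mathbf E(s)\psi_y|\psi_{y'})$. Define
$$\tilde\rho^\pm_s(y,y')=\hbar^{(n-1)/2}\,e^{(\phi_\pm(y)+\phi_\pm(y'))/\hbar}\,\rho_s^\pm(y,y').$$
For $y=y(t,\sigma)$ and $y'=y(t',\sigma')$, (7.1) gives
$$\tilde\rho_s^\pm(y,y')\,ds=e^{(t+t')s}\,m_{y,y'}(ds).\tag{7.3}$$

We write $y\rightsquigarrow(t,\Xi)$ if $y=y(t_h,\sigma_h)$ with $t_h\to t$ and $(\sigma_h-x_0)/\sqrt\hbar\to\Xi$. Let $\tau_*\in\,]0,\infty]$ be the least period of the real trajectory through $(x_0,0)$ for the limit potential. It is infinite on the side of the sea, and on both sides in case II.

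**Lemma 7.1.** *The total variation of $m_{y,y'}$ on intervals of length one is uniformly bounded. If $y\rightsquigarrow(t,\Xi)$, $y'\rightsquigarrow(t,\Xi')$ and $\hat g\in C_0^\infty(]-\tau_*,\tau_*[)$, then*
$$\int g\,dm_{y,y'}\longrightarrow k_t(\Xi-\Xi')\int g\,ds .$$

**Proof.** This is a local Weyl law for coherent states, of the type proved in [PU]. For bounded $\tau$, $e^{i\tau H/\hbar}\psi_y$ is a wave packet centered at $\exp(-\tau H_p)(\sigma,0)$, with a profile that is bounded in $\mathcal S$. Indeed, the profile solves a Schrödinger equation with potential $\mathcal V_\hbar(x(\tau),X)$, and one commutes this equation with $X^\alpha\partial_X^\beta$.

Put $c(\tau)=(e^{i\tau H/\hbar}\psi_y|\psi_{y'})$. Since $H_p\ne0$ at $(x_0,0)$, we get $c(\tau)=\mathcal O(\langle\tau/\sqrt\hbar\rangle^{-2})$. This holds for small $\tau$ when $y=y'$, and on compact subsets of $]-\tau_*,\tau_*[$ in the situation of the second assertion. Now
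$$\int g\,dm_{y,y'}=\frac1{2\pi}\int\hat g(\sqrt\hbar\,r)\,c(\sqrt\hbar\,r)\,dr .$$
Apply this to the translates of a function $g\ge0$ for which $\hat g$ has small support. This gives the first assertion for $y=y'$, and then in general by the Cauchy–Schwarz inequality.

In the variable $X=(x-x_0)/\sqrt\hbar$, the operator $H/\sqrt\hbar$ converges on $\mathcal S$ to multiplication by $\mathcal V'(x_0)\cdot X$. Hence
$$c(\sqrt\hbar\,r)\longrightarrow\int e^{ir\mathcal V'(x_0)\cdot X}\,\Psi_t(X-\Xi)\,\Psi_t(X-\Xi')\,dX,$$
and the second assertion follows by dominated convergence. $\square$

On the side of the sea we need pointwise convergence in $s$.

**Lemma 7.2.** *For small $t>0$, $\tilde\rho_s^+$ is bounded near $(\gamma(t),\gamma(t))$. It tends to $e^{2ts}k_t(\Xi-\Xi')$ when $y\rightsquigarrow(t,\Xi)$ and $y'\rightsquigarrow(t,\Xi')$. Both statements are locally uniform in $s\in\,]-L,L[$.*

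**Proof.** Let $(Q/\hbar-\zeta)v=0$ in the ball $B=B(x_+,1)$, with $\zeta\in\mathcal R$ and $\|v\|_{L^2(B)}=1$. We claim that
$$|v(y)|\le C\hbar^{(1-n)/4}e^{-\phi_+(y)/\hbar}.\tag{7.4}$$
Let $\kappa\in C_0^\infty(B)$ be equal to $1$ on $B(x_+,\frac12)$. The function $(Q/\hbar-\zeta)\kappa v$ is bounded in $L^2$ and vanishes on that smaller ball. By the Feynman–Kac formula, the heat kernel between $y$ and its support is $\mathcal O(e^{-c/(t\hbar)})$ for times at most $t$. Duhamel's formula and (7.1) give
$$v(y)=\hbar^{-n/4}e^{-\phi_+(y)/\hbar}\big(e^{t\zeta}(\kappa v|\psi_y)+\mathcal O(\hbar^\infty)\big).$$

The wave packet $\psi_y$ stays in the smaller ball for small real times. So if $\hat g$ has small support, Duhamel's formula for the unitary group gives
$$g(\zeta)(\kappa v|\psi_y)=(\kappa v|\bar g(Q/\hbar)\psi_y)+\mathcal O(\hbar^\infty).$$
The right hand side is $\mathcal O(\hbar^{1/4})$ by Lemma 7.1. We can choose $g$ with $|g|\ge1$ on $\mathcal R$, and (7.4) follows.

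Apply (7.4) to $D(\zeta)$ in both variables, using (4.2). It follows that $\tilde\rho^+_s(y,y')$ has a bounded holomorphic extension to $s\in\mathcal R$. Since $\tau_*=\infty$, Lemma 7.1 and (7.3) identify its weak limit on the real axis. Montel's theorem makes the convergence locally uniform. $\square$

## 8. Crossing the barrier

We use the matrices $\mathsf A,\mathsf A_-,\mathsf N,\mathsf H$ of Appendix A. In limit formulas they refer to the limit potential. The coordinates $(t,\sigma)$ issued from the shore are defined near all of $\gamma(]0,T[)$, and their Jacobian on $\gamma$ is $J=|\dot\gamma|\det\mathsf A$. Let $\mathsf g_t$ be the centered Gaussian density on $\mathbb R^{n-1}$ with covariance $2\mathsf N(t)$.

**Lemma 8.1.** *Let $0<t<T$, and suppose that $\gamma([0,t])$ stays at a positive distance from $\operatorname{supp}W$. Then $\tilde\rho_s^+$ is bounded near $(\gamma(t),\gamma(t))$. If $y\rightsquigarrow(t,\Xi)$ and $y'\rightsquigarrow(t,\Xi')$, then, locally uniformly in $s$,*
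$$\tilde\rho_s^+(y,y')\longrightarrow\frac{e^{2ts}}{2\pi J(t)}\,\mathsf g_t(\Xi-\Xi').$$

**Proof.** In each variable, $\tilde\rho^+_s$ solves
$$(\hbar\Delta-2\nabla\phi_+\cdot\nabla)a=(\Delta\phi_+-s)a.\tag{8.1}$$
We use the associated diffusion, a device familiar in tunneling problems since [JMS]. Let $Y$ and $Y'$ be independent solutions of $dY=-2\nabla\phi_+(Y)\,dr+\sqrt{2\hbar}\,d\mathbf b$, starting from $y$ and $y'$, where $\mathbf b$ is a standard Brownian motion. By Itô's formula,
$$\tilde\rho_s^+(Y_r,Y_r')\,\exp\int_0^r\big(2s-\Delta\phi_+(Y)-\Delta\phi_+(Y')\big)$$
is a local martingale.

Fix a small $t_1>0$. Stop at time $t-t_1$, or earlier if one of the processes deviates from the deterministic trajectory by a small fixed distance. Early stopping has probability $\mathcal O(e^{-c/\hbar})$, by Gronwall's inequality and the Gaussian tail of $\sup|\mathbf b|$. Its contribution tends to zero, because $\tilde\rho^+_s=\mathcal O(e^{\epsilon/\hbar})$ for every $\epsilon>0$ by (4.7). Otherwise both processes end near $\gamma(t_1)$, where Lemma 7.2 applies. This proves boundedness.

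Along $\gamma$ we have $\frac d{dt}\ln J=2\Delta\phi_+$. So the exponential factor tends to $e^{2(t-t_1)s}J(t_1)/J(t)$. The drift preserves $\sigma$, so
$$d\sigma(Y)=\sqrt{2\hbar}\,\sigma'(Y)\,d\mathbf b+\mathcal O(\hbar)\,dr .$$
On $\gamma$ we have $\sigma'=\mathsf A^{-1}\Pi$, where $\Pi$ is the projection orthogonal to $\dot\gamma$. By (A.1), the final value of $(\sigma(Y)-x_+)/\sqrt\hbar$ converges in law to a Gaussian vector with mean $\Xi$ and covariance $\mathsf N(t)-\mathsf N(t_1)$.

By Lemma 7.2, the limit of $\tilde\rho_s^+$ exists. It equals $e^{2ts}J(t_1)/J(t)$ times the convolution of $k_{t_1}$ with the Gaussian density of covariance $2(\mathsf N(t)-\mathsf N(t_1))$, evaluated at $\Xi-\Xi'$. This cannot depend on $t_1$. We let $t_1\to0$ and use (7.2). $\square$

We also need derivatives. Suppose that $a$ is bounded on a fixed open set, has values in a Hilbert space, and satisfies $(\hbar^2\Delta-2\hbar\nabla\phi_\pm\cdot\nabla)a=\mathcal O(\hbar)$. Then
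$$\hbar\nabla a\to0\quad\text{locally uniformly.}\tag{8.2}$$
To see this, pair $a$ with unit vectors and dilate by $\hbar$ around any sequence of points. A subsequence converges in $C^1_{\rm loc}$ to a bounded solution on $\mathbb R^n$ of $(\Delta-\xi_0\cdot\nabla)a=0$, for some $\xi_0\in\mathbb R^n$. Its Fourier transform is supported at $0$, so it is constant. We shall apply (8.2) to $\tilde\rho_s^+$ in each variable, and to $\hbar^{(n-1)/4}e^{\phi_-/\hbar}\mathbf u$, which is bounded by Lemma 7.1.

**Proof of Proposition 2.1 in cases II and III.** Let $\Sigma=\partial\Omega_{3\delta}$, with exterior normal $\mathbf n$. For small $\delta$ the geodesic $\gamma$ crosses $\Sigma$ once, transversally, at a time $t$ with $T-t\asymp\sqrt\delta$. Near $\gamma(t)$, Lemma 8.1 applies to $\rho^+$. Lemma 7.1 applies to $\rho^-$ with the time $T-t$, since $t_0$ does not depend on $\delta$ when $H=P$.

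If $(P/\hbar-s)u=0$ and $(Q/\hbar-s)v=0$, Green's formula gives
$$\int wuv\,dx=\hbar\int_\Sigma(u\,\partial_{\mathbf n}v-v\,\partial_{\mathbf n}u)\,d\Sigma .$$
We use this in both variables of $\operatorname{tr}(w\rho_s^+w\rho_s^-)=\iint w(y)w(y')\rho_s^+(y,y')\rho^-_s(y,y')\,dy\,dy'$. The main term of (5.7) becomes an integral over $\Sigma\times\Sigma$.

The total variation of $\rho_s^-(y,y')\,ds$ on $[-L,L]$ is at most $\|\mathbf u(y)\|\,\|\mathbf u(y')\|$, and similarly for derivatives. On $\Sigma$ we have $\phi_++\min(\phi_+,\phi_-)\ge S$. Equality holds only at $\gamma(t)$, because $\phi_+\ge3S/4$ and the minimal geodesic is unique. By (4.5), (4.7) and (4.8), we may restrict the integral to a small fixed neighborhood of $(\gamma(t),\gamma(t))$, with an error $o(e^{-2S/\hbar})$.

In this neighborhood we parametrize $\Sigma$ by $X=\Pi(y-\gamma(t))/\sqrt\hbar$. Then
$$(\phi_++\phi_--S)/\hbar\ge cX^2,\qquad(\phi_++\phi_--S)/\hbar\longrightarrow\tfrac12\mathsf HX\cdot X .$$
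By (8.2), only the derivatives that fall on the exponentials contribute to the limit. They give the density $\partial_{\mathbf n}(\phi_--\phi_+)\,d\Sigma$, which is asymptotic to $|\dot\gamma(t)|\,\hbar^{(n-1)/2}dX$. The limit coordinates of $y$ are $\Xi=\mathsf A^{-1}X$ from the sea and $\Xi=\mathsf A_-^{-1}X$ from the well. Lemma 8.1, (7.3) and dominated convergence now give
$$e^{2S/\hbar}\sum_j\Gamma_jf(s_j)=\int f(s)\,e^{2Ts}\,m_h(ds)+o(1),\tag{8.3}$$
where
$$m_h=\frac{|\dot\gamma(t)|}{2\det\mathsf A(t)}\iint e^{-\frac12(\mathsf HX\cdot X+\mathsf HX'\cdot X')}\ \mathsf g_t\big(\mathsf A^{-1}(X-X')\big)\ m_{y,y'}\,dX\,dX' .$$

By Lemma 7.1, $m_h$ has uniformly bounded variation on unit intervals. Moreover $\int g\,dm_h\to c_\delta\int g\,ds$ when $\hat g\in C_0^\infty(]-\tau_*,\tau_*[)$, where $\tau_*$ refers to the well. The constant $c_\delta$ is obtained by replacing $m_{y,y'}$ by $k_{T-t}(\mathsf A_-^{-1}(X-X'))$. When $\delta\to0$ we have $t\to T$ and $\mathsf A_-\to1$. By (7.2) and (A.3), with all matrices taken at $T$,
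$$\lim_{\delta\to0}c_\delta=\frac{\det(4\pi\mathsf N)^{-1/2}\,\det(\mathsf H/\pi)^{-1/2}}{4\pi\det\mathsf A}=\frac1{4\pi\,|\det(1-\mathcal P)|^{1/2}}.$$

In the original variables $S'(E)=-T(E)$. Hence, locally uniformly in $s$,
$$\Lambda(E+hs)=e^{-2S/\hbar}\,e^{2Ts}\,|\det(1-\mathcal P)|^{-1/2}(1+o(1)).$$
Since $L$ is arbitrary, (8.3) shows that $\nu_{E,h}$ is locally bounded, and that $\nu_{E,h}-4\pi|\det(1-\mathcal P)|^{1/2}m_h\to0$ vaguely. A vague limit $\nu$ is therefore uniformly bounded on unit intervals, and
$$\int g\,d\nu=4\pi|\det(1-\mathcal P)|^{1/2}c_\delta\int g\,ds$$
for the functions $g$ above. The measure $\nu$ does not depend on $\delta$. Letting $\delta\to0$ gives (2.2) with $\tau_*$ in place of $\tau_0$.

The field $H_p$ is globally Lipschitz, so the periods of its non-constant orbits are bounded below by some $\tau_0>0$. Under the hypothesis of (C) we have $\tau_*=\infty$, and $\nu$ is the Lebesgue measure. $\square$

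## 9. End of the proof

**Parts (B) and (C).** Fix $g\ge0$ with $\int g=1$ and $\hat g\in C_0^\infty(]-\tau_0,\tau_0[)$. By (2.2), every limit $\nu$ satisfies $\nu*g=1$. So its mass on unit intervals is bounded by a constant that depends only on $g$. For every bounded interval $J$,
$$\big|\nu(J)-|J|\big|\le\int|1_J-1_J*\check g|\,d\nu\le C_2,$$
with $C_2$ independent of $J$ and $\nu$.

Fix a large $L_1$. Arguing by contradiction with sequences, we get $|\nu_{E,h}(J)-|J||\le C_2+1$ for small $h$, all $E$, and all intervals $J\subset[0,2L_1]$. We cut $[a,b]$ into intervals with lengths between $L_1h$ and $2L_1h$. The relative error in (1.7) is then at most $(C_2+1)/L_1$, which proves (B). In (C) we may now assume that $(b-a)/h$ is bounded, and the claim is the last assertion of Proposition 2.1.

**Part (A).** In the original variables, choose $0\le\chi\le1$, supported in $\widetilde{\mathscr U}\cup\{0\}$, smooth outside $0$, and homogeneous of degree $0$ near $0$. We require $\chi=1$ near $\overline{\mathscr U}_0\setminus\{0\}$ and, close to $0$, on a conic neighborhood of $\{V_2\le0,\ x_n<0\}$. We claim that
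$$\sum_{\Im z\ge-C_0h}f\Big(\frac{\Re z-E}h\Big)=\operatorname{tr}\Big(\chi f\Big(\frac{P-E}h\Big)\Big)+\mathcal O\big(\langle E/h\rangle^{-2}\big),\tag{9.1}$$
uniformly for $E_1\le E\le C_0h$ and for $f$ in a bounded subset of $C_0^\infty(\mathbb R)$. It suffices to obtain an error $\mathcal O(e^{-c/\hbar})$ along sequences of the three kinds in Section 3. In case I this just means $\mathcal O(1)$.

We return to the dilated notation. By (5.6) and Proposition 6.1, the local integrals of $y|\ln|\Theta||$ are $\mathcal O(e^{-c/\hbar})$. By (5.3), so are the local sums of the $\Gamma_j$. Apply (5.3) with $F$ equal to $f(s)-\frac12y^2f''(s)$ near the real axis. Then $\Delta F=\mathcal O(y)$, so
$$\sum_{\Gamma_j\le C_0}f(s_j)=\frac1{2\pi i}\int f\,\frac{\Theta'}\Theta\,ds+\mathcal O(e^{-c/\hbar}).$$

We have $\Theta'/\Theta=\operatorname{tr}\big(B_+'(1-B_+)^{-1}-B_-'(1-B_-)^{-1}\big)$. Cyclic permutation is allowed in such differences, since corresponding factors differ by trace class operators. Using (5.1), we obtain on the real axis
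$$\frac{\Theta'}\Theta-2\pi i\operatorname{tr}(1_Z\rho_s^-1_Z)=-\operatorname{tr}(1_ZD1_Z)+\sum_\pm\pm\operatorname{tr}\big(w^{1/2}M_\pm w^{1/2}(1-B_\pm)^{-1}\big).$$
By (4.6), the first term on the right is $\mathcal O(e^{-c/\hbar})$. The other two are holomorphic in $\pm y>0$, and are $\mathcal O(e^{-c/\hbar}/|y|)$ there. Their integrals against $f$ are therefore $\mathcal O(e^{-c/\hbar})$, by Stokes' formula with an almost holomorphic extension of $f$.

Finally, $V\ge c\langle x\rangle^2$ on the support of $1_Z-\chi$, except on a bounded set in case I. By (4.8) we may replace $1_Z$ by $\chi$. This proves (9.1).

Now approximate $1_{[a,b]}$ from above and from below by smooth functions that differ from it only within distance $h$ of $a$ and $b$. Decompose them with a partition of unity at scale $h$. The errors in (9.1) add up to $\mathcal O(1)$. Part (A) follows from (B.1), since $\omega$ is Lipschitz. $\square$

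**Proof of Corollary 1.2.** We have
$$Y=\frac h{4\pi}\int_{[E_1/h,\,C_0]}\Lambda(hs)\,e^{-\tau s}\,\nu_{0,h}(ds),$$
and $\nu_{0,h}$ has uniformly bounded mass on the unit intervals of this range. In case (a) the integrand is $\mathcal O(e^{-c|s|})$ for $s\le0$. So Proposition 2.1 gives $Y/h\to(4\pi)^{-1}\int_{-\infty}^{C_0}\Lambda_0(s)e^{-\tau s}ds$. It remains to sum over $\alpha$, using
$$\int_{\mathbb R}\ln(1+e^{2\pi s/\lambda})\,e^{-\tau s}\,ds=\frac\pi{\tau\sin(\tau\lambda/2)}.$$
In case (b), $\Lambda(E)e^{-\tau E/h}$ is asymptotically a Gaussian of width $\sqrt h$ around $E_*$. Part (B) applies on that scale, and Laplace's method gives the result. $\square$

## Appendix A. The instanton

We shift the energy to $0$, so that $dV\ne0$ on $V^{-1}(0)$. We use the following classical facts about the metric $V_+dx^2$; see [Ko] and [HS, Section 10]. A minimal geodesic that leaves the sea is, after reparametrization, a solution $y(t,\sigma)$ of $\ddot y=2V'(y)$ starting at rest from a point $\sigma$ of the shore. An interior point of a minimal geodesic is neither a focal point nor a cut point. Hence $(t,\sigma)$ are coordinates near $\gamma(]0,T[)$, the function $\phi_+$ is smooth there, and $2\nabla\phi_+(y)=\dot y$. The same holds from the side of the well.

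**Jacobi fields.** The unit tangent $e=\dot\gamma/|\dot\gamma|$ extends smoothly to $[0,T]$, and is even about both end points. Let $\Pi$ be the orthogonal projection onto $e^\perp$, which we identify with $\mathbb R^{n-1}$ by a parallel orthonormal frame. Write a variation at fixed energy as $X+ae$ with $X\perp e$. The linearized energy relation is $\dot a=a\frac d{dt}\ln|\dot\gamma|+2\dot e\cdot X$. Inserting it into the linearized equation of motion gives
$$\ddot X=\big(2\Pi V''\Pi-3\,\dot e\otimes\dot e\big)X .$$
The coefficient is smooth, symmetric, and even about $0$ and $T$. The map $\mathcal P$ is the monodromy of this equation over $[0,2T]$.

Let $\mathsf A,\mathsf B,\mathsf A_-$ be the matrix solutions with
$$(\mathsf A,\dot{\mathsf A})(0)=(1,0),\qquad(\mathsf B,\dot{\mathsf B})(0)=(0,2),\qquad(\mathsf A_-,\dot{\mathsf A}_-)(T)=(1,0).$$
Then $\mathsf A=\Pi\,\partial_\sigma y$ is invertible on $[0,T[$, and $\mathsf A_-$ is invertible on $]0,T]$. Put $\mathsf C=\frac12\dot{\mathsf A}(T)$. Since Wronskians are constant,
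$$\mathsf N(t):=\mathsf A^{-1}\mathsf B=2\int_0^t\mathsf A^{-1}(\mathsf A^{-1})^{\top}dr>0.\tag{A.1}$$
For the same reason, the Hessian of $\phi_++\phi_-$ on $e^\perp$ is
$$\mathsf H(t)=\tfrac12\big(\dot{\mathsf A}\mathsf A^{-1}-\dot{\mathsf A}_-\mathsf A_-^{-1}\big)=(\mathsf A_-^{-1})^{\top}\mathsf C\,\mathsf A^{-1}.\tag{A.2}$$
It is non-negative, because $\phi_++\phi_-\ge S$ with equality on $\gamma$.

Let $\mathsf M$ be the symplectic map from time $0$ to time $T$ in the variables $(X,\frac12\dot X)$, and let $\iota=\operatorname{diag}(1,-1)$. By evenness, $\mathcal P=\iota\mathsf M^{-1}\iota\mathsf M$. Multiplying out gives
$$\mathcal P+\mathcal P^{-1}-2=4\operatorname{diag}\big(\mathsf B(T)^\top\mathsf C,\ \mathsf C^\top\mathsf B(T)\big).$$
So $\det(1-\mathcal P)\ne0$ implies that $\mathsf C$ is invertible, and then $\mathsf H>0$ on $]0,T[$.

The positive matrix $(\mathsf A_-^\top\mathsf H\mathsf A_-)^{-1}=\mathsf A_-^{-1}\mathsf A\,\mathsf C^{-1}$ has derivative $2\mathsf A_-^{-1}(\mathsf A_-^{-1})^\top>0$. It is therefore still positive at $T$. Thus $\mathsf A(T)$ is invertible, and $\mathsf N$ and $\mathsf H$ extend to positive matrices at $T$. At that time $\mathsf B^\top\mathsf C=\mathsf N\,\mathsf A^\top\mathsf H\mathsf A$, which has positive eigenvalues. Writing them as $\sinh^2(\ell_j/2)$, we find that $\mathcal P$ has the eigenvalues $e^{\pm\ell_j}$, and
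$$|\det(1-\mathcal P)|=\prod_j4\sinh^2(\ell_j/2)=(\det\mathsf A)^2\det(4\mathsf N\mathsf H)\big|_{t=T}.\tag{A.3}$$

**Dependence on the energy.** Consider the dilated potentials of cases II and III. A geodesic of bounded length can meet $\partial\widetilde{\mathscr U}$ only in a bounded set, since $V\ge c\langle x\rangle^2$ there. Since $V+|dV|\ge c$ in the barrier, it gains a definite length in each unit of time. So its duration is bounded, and it stays in a fixed bounded set. On that set, $\phi_-\to0$ on $\overline\Omega_{3\delta}$ as $\delta\to0$. This gives the bound $\phi_+\ge3S/4$ used in Section 4.

It also follows that minimal geodesics accumulate only at minimal geodesics of the limit potential. Suppose that the limit instanton is unique and non-degenerate. The implicit function theorem for its Poincaré map then shows that the approximating instantons are unique and non-degenerate too. By the inverse function theorem, the coordinates $(t,\sigma)$ and the functions $\phi_\pm$ converge in $C^\infty$ near compact parts of the open arc. In particular, admissibility is an open condition and $S$ is smooth. The identity $S'=-T$ is the usual relation between action and period.

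For the limit $1+V_2$ we have $1+V_2\ge1-\lambda^2x_n^2/4$, with equality only on the $x_n$-axis. So the only minimal geodesic is the segment $|x_n|\le2/\lambda$ of that axis. It has $S=T=\pi/\lambda$ and $\ell_j=2\pi\mu_j/\lambda$, which gives the limits stated in Section 1. Finally, by (1.5), a bounded trajectory over $\mathscr S_E$ with $|E|$ small must stay near $0$. This is impossible, since $\ddot x_n\ge cx_n>0$ there. Hence all small negative energies are admissible.

## Appendix B. Volume functions

We show that, in the original variables and with $\chi$ as in Section 9,
$$\operatorname{tr}\big(\chi\,1_{]-\infty,E]}(P)\big)=(2\pi h)^{-n}\big(\omega(E)+\mathcal O(h)\big),\qquad E_1-h\le E\le(C_0+1)h.\tag{B.1}$$

We use the local Weyl law [Iv], [So]. Let $\psi\in C_0^\infty$, and suppose that $|V-E|+|dV|\ge c$ near $\operatorname{supp}\psi$. Then
$$\operatorname{tr}\big(\psi\,1_{]-\infty,E]}(P)\big)=(2\pi h)^{-n}\iint_{p\le E}\psi\,dx\,d\xi+\mathcal O(h^{1-n}).$$
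The remainder is uniform when $E$ is bounded above and $\psi,V$ are bounded in $C^\infty$ on a fixed neighborhood of $\operatorname{supp}\psi$.

This applies directly to the part of $\chi$ away from $0$. Near $0$ we use Ivrii's rescaling method, and cut $\chi$ into dyadic pieces supported in $|x|\asymp r$, with $\sqrt h\le r\ll1$. After the dilation $x=rx'$, the parameter is $h/r^2$ and the energy $E/r^2$ is bounded above. The potential $r^{-2}V(rx')$ is bounded in $C^\infty$, and its gradient is bounded below. The errors add up to $\sum_r\mathcal O((r^2/h)^{n-1})=\mathcal O(h^{1-n})$, since $n\ge2$. The remaining piece is supported in $|x|\le C\sqrt h$. It contributes $\mathcal O(1)$ to the trace, by elliptic regularity at that scale, and $\mathcal O(1)$ to the Weyl term.

Finally, $\iint_{p\le E}\chi\,dx\,d\xi$ is a constant multiple of $\int\chi\,(E-V)_+^{n/2}dx$. It is Lipschitz in $E$ and equals $\omega(E)$ for $E\le0$. This proves (B.1).

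## References

[Af] I. Affleck, *Quantum-statistical metastability*, Phys. Rev. Lett. 46 (1981).

[BFRZ] J.-F. Bony, S. Fujiié, T. Ramond, M. Zerzeri, *Resonances for homoclinic trapped sets*, Astérisque 405 (2018).

[CC] C. Callan, S. Coleman, *Fate of the false vacuum II*, Phys. Rev. D 16 (1977).

[CDKS] J.-M. Combes, P. Duclos, M. Klein, R. Seiler, *The shape resonance*, Comm. Math. Phys. 110 (1987).

[CW] S. Creagh, N. Whelan, *A matrix element for chaotic tunnelling rates and scarring intensities*, Ann. Phys. 272 (1999), arXiv:chao-dyn/9808014.

[DM] M. Dalla Venezia, A. Martinez, *Widths of highly excited shape resonances*, Ann. Henri Poincaré 18 (2017), arXiv:1603.06791.

[DS] M. Dimassi, J. Sjöstrand, *Spectral asymptotics in the semi-classical limit*, Cambridge Univ. Press, 1999.

[DZ] S. Dyatlov, M. Zworski, *Mathematical theory of scattering resonances*, Amer. Math. Soc., 2019.

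[ET] K. D. Elworthy, A. Truman, *Classical mechanics, the diffusion (heat) equation and the Schrödinger equation on a Riemannian manifold*, J. Math. Phys. 22 (1981).

[FLM] S. Fujiié, A. Lahmar-Benbernou, A. Martinez, *Width of shape resonances for non globally analytic potentials*, J. Math. Soc. Japan 63 (2011).

[FR] S. Fujiié, T. Ramond, *Matrice de scattering et résonances associées à une orbite hétérocline*, Ann. Inst. H. Poincaré Phys. Théor. 69 (1998).

[HS] B. Helffer, J. Sjöstrand, *Résonances en limite semi-classique*, Mém. Soc. Math. France 24–25 (1986).

[Hu] W. Hunziker, *Distortion analyticity and molecular resonance curves*, Ann. Inst. H. Poincaré Phys. Théor. 45 (1986).

[Iv] V. Ivrii, *Microlocal analysis and precise spectral asymptotics*, Springer, 1998.

[JMS] G. Jona-Lasinio, F. Martinelli, E. Scoppola, *New approach to the semiclassical limit of quantum mechanics I*, Comm. Math. Phys. 80 (1981).

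[Ko] V. V. Kozlov, *The principle of least action and periodic solutions in problems of classical mechanics*, J. Appl. Math. Mech. 40 (1976).

[La] J. S. Langer, *Theory of the condensation point*, Ann. Phys. 41 (1967).

[Mi] W. H. Miller, *Semiclassical limit of quantum mechanical transition state theory for nonseparable systems*, J. Chem. Phys. 62 (1975).

[Mo] P. A. Moldauer, Phys. Rev. 157 (1967), 907.

[NSZ] S. Nakamura, P. Stefanov, M. Zworski, *Resonance expansions of propagators in the presence of potential barriers*, J. Funct. Anal. 205 (2003).

[PRM] U. Peskin, H. Reisler, W. H. Miller, *On the relation between unimolecular reaction rates and overlapping resonances*, J. Chem. Phys. 101 (1994).

[PU] T. Paul, A. Uribe, *On the pointwise behavior of semi-classical measures*, Comm. Math. Phys. 175 (1996).

[Si] M. Simonius, Phys. Lett. B 52 (1974), 279.

[Sm] B. Simon, *On positive eigenvalues of one-body Schrödinger operators*, Comm. Pure Appl. Math. 22 (1969).

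[So] A. V. Sobolev, *Quasi-classical asymptotics of local Riesz means for the Schrödinger operator in a moderate magnetic field*, Ann. Inst. H. Poincaré Phys. Théor. 62 (1995).

[SZ] J. Sjöstrand, M. Zerzeri, *Resonances over a potential well in an island*, arXiv:2004.02207.
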